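\documentclass[reqno,a4paper,10pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\bS{\mathbb S}
\def\bB{\mathbb B}
\def\R{\mathbf R}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cM{\mathcal M}

\title{Sharp isoperimetric and Wente inequalities of higher order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the volume enclosed by a map $u:\bS^n\to\R^{n+1}$, with the best possible constant, by a power of its conformally invariant $H^{n/2}$ energy. The M\"obius parametrizations of round spheres are the only extremals, and they are quadratically stable. This determines, in every dimension, the best constant in Wente's energy inequality for $(-\Delta)^{n/2}$ with data in $\dot H^{n/2}$. We deduce these results from a sharp inequality for wedge products of exact forms. Sharp trace inequalities of orders four and six for the Jacobian determinant on balls are also obtained.
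\end{abstract}

\maketitle

\section{Introduction}

The starting point of this paper is the isoperimetric inequality for parametrized surfaces, on which Wente \cite{Wen69} and Brezis and Coron \cite{BC84,BC85} built the variational theory of surfaces of constant mean curvature. Its energy is that of the Laplacian, so we call it an inequality of order two. We first review it, and then explain what is missing in higher order.

Throughout the paper $n\geqslant2$, and $\bB^{n+1}$ is the unit ball of $\R^{n+1}$. Its boundary $\bS^n$ has surface measure $d\omega$ and total area $\omega_n$, and we put $d\sigma=d\omega/\omega_n$. The normalized volume enclosed by a smooth map $u:\bS^n\to\R^{n+1}$ is
\begin{equation}\label{eq:V}
V(u)=\int_{\bS^n}\det(u,\partial_1u,\dots,\partial_nu)\,d\sigma=\frac1{|\bB^{n+1}|}\int_{\bB^{n+1}}\det DU\,dx .
\end{equation}
Here $\partial_1,\dots,\partial_n$ is a positively oriented orthonormal frame and $U$ is any smooth extension of $u$. We also set
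\[
\cM=\big\{y+r\phi\ :\ y\in\R^{n+1},\ r\geqslant0,\ \phi\text{ a M\"obius transformation of }\bS^n\big\},
\]
where $\phi$ may reverse the orientation.

\begin{theorem}[Isoperimetric inequality of order two; see \cite{Wen69,BC85}]\label{thmOrder2}
Every $u\in H^1(\bS^2;\R^3)$ satisfies
\begin{equation}\label{eq:Order2}
|V(u)|^{2/3}\leqslant\frac12\int_{\bS^2}|\nabla u|^2d\sigma .
\end{equation}
Moreover, equality holds if, and only if, $u\in\cM$.
\end{theorem}

The dual form of \eqref{eq:Order2} is Wente's energy inequality. It says that the finite energy solution of $-\Delta\psi=\det D(u_1,u_2)$ in $\R^2$ obeys
\begin{equation}\label{eq:Wente2}
\|\nabla\psi\|_{L^2}\leqslant\sqrt{\frac3{32\pi}}\,\|\nabla u_1\|_{L^2}\|\nabla u_2\|_{L^2}.
\end{equation}
The best constants in estimates of this type were found by Ge \cite{Ge98}. Those in the companion $L^\infty$ estimate were found by Baraket \cite{Bar96} and Topping \cite{Top97}. There is also a version of order one: Hurwitz's Fourier series formula \cite{Hur02} bounds the area enclosed by a plane curve sharply by its $H^{1/2}$ energy.

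In dimension $n$, the conformally invariant quadratic energy is
\[
E(u)=\frac1{n!}\int_{\bS^n}u\cdot P_nu\,d\sigma ,
\]
where $P_n$ multiplies spherical harmonics of degree $\ell$ by $\ell(\ell+1)\cdots(\ell+n-1)$; see \cite{Bec93,Bra95}. Thus $P_2$ is the positive Laplacian and $P_4$ is the Paneitz operator, and the identity map has $E=V=1$. The estimate $|V|\leqslant CE^{(n+1)/2}$ holds with some constant $C$. Much finer Jacobian estimates are known, again with unspecified constants \cite{CLMS93,BN11}. This leads to the question: \textit{what is the best constant in the isoperimetric inequality of order $n$, and which maps attain it?} To our knowledge, the answer was not known for any $n\geqslant3$.

Inequality \eqref{eq:Order2} is proved by bounding the volume by the area and the area by the Dirichlet integral. In dimension $n$ the same argument gives a sharp bound in terms of $\|\nabla u\|_{L^n}$; see \cite{LZ22}. Baraket and Dammak \cite{BD05} studied the polyharmonic Wente problem with data measured in that norm. However, passing through $\|\nabla u\|_{L^n}$ loses the sharp constant when $n\geqslant3$, because the identity is not an extremal of the embedding $H^{n/2}\subset W^{1,n}$. Indeed, a linear map satisfies
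\[
\Big(\int_{\bS^n}|\nabla u|^nd\sigma\Big)^{2/n}\geqslant\int_{\bS^n}|\nabla u|^2d\sigma=nE(u),
\]
and the inequality is strict unless $u$ is a multiple of an orthogonal map.

This paper has two aims. The first is to answer the question above in every dimension.

\begin{theorem}[Isoperimetric inequality of order $n$]\label{thmIso}
Let $n\geqslant2$. Every $u\in H^{n/2}(\bS^n;\R^{n+1})$ satisfies
\begin{equation}\label{eq:Iso}
|V(u)|^{\frac2{n+1}}\leqslant\frac1{n!}\int_{\bS^n}u\cdot P_nu\,d\sigma .
\end{equation}
Equality holds if, and only if, $u\in\cM$. Moreover, there is $c_n>0$, depending only on $n$, such that
\begin{equation}\label{eq:Stab}
E(u)-|V(u)|^{\frac2{n+1}}\geqslant c_n\inf_{w\in\cM}E(u-w).
\end{equation}
\end{theorem}

Here and below, multilinear expressions such as $V$ are extended from smooth data by continuity; see Lemma \ref{lemBounded}.

To state the analogue of \eqref{eq:Wente2}, let $\dot H^{n/2}(\R^n)$ be the homogeneous Sobolev space of functions modulo constants, with norm $\|(-\Delta)^{n/4}u\|_{L^2}$. Let $\mathcal S(x)=(2x,|x|^2-1)/(1+|x|^2)$ be the inverse stereographic projection.

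\begin{theorem}[Wente inequality of order $n$]\label{thmWente}
Let $n\geqslant2$, let $u_1,\dots,u_n\in\dot H^{n/2}(\R^n)$ be nonconstant, and let $\psi\in\dot H^{n/2}(\R^n)$ be the solution of
\[
(-\Delta)^{n/2}\psi=\det D(u_1,\dots,u_n).
\]
Then
\begin{equation}\label{eq:Wente}
\|\psi\|_{\dot H^{n/2}}\leqslant W_n\prod_{i=1}^n\|u_i\|_{\dot H^{n/2}},\qquad
W_n=\frac{\omega_n}{n+1}\Big(\frac{n+1}{n!\,\omega_n}\Big)^{\frac{n+1}2}.
\end{equation}
Moreover, equality holds if, and only if, $u_i=y_i+r_i(\phi\circ\mathcal S)_i$ for $1\leqslant i\leqslant n$, with real constants $y_i,r_i$ and a M\"obius transformation $\phi$ of $\bS^n$.
\end{theorem}

For example, $W_2=\sqrt{3/(32\pi)}$, $W_3=1/(18\pi^2)$, and $W_4=5\sqrt5/(12288\pi^3)$.

Our second aim is to place these theorems in a family of inequalities for differential forms. For $1\leqslant k\leqslant n$, the Hodge Laplacian $\Delta_H=dd^*+d^*d$ on exact $k$-forms of $\bS^n$ has the eigenvalues
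\[
\lambda_{k,\ell}=(\ell+k-1)(\ell+n-k),\qquad\ell\geqslant1 .
\]
If $F=\sum_\ell F_\ell$ is the corresponding expansion of an exact $k$-form, we put
\begin{equation}\label{eq:Norm}
\|F\|^2=\frac{(n+1)\,k!}{(n+1-k)!}\sum_{\ell\geqslant1}\frac{\Gamma(\ell+n-k)}{\Gamma(\ell+k)}\int_{\bS^n}|F_\ell|^2d\sigma .
\end{equation}
This is the conformally invariant $H^{n/2-k}$ norm on exact forms; compare \cite{BOO96,BG05}. We denote the resulting Hilbert space by $\cH^k$. A constant form $\theta\in\Lambda^k\R^{n+1}$ is identified with its pull-back to $\bS^n$, and the normalization gives $\|\theta\|=|\theta|$.

Fix integers $\mathbf k=(k_1,\dots,k_m)$ with
\begin{equation}\label{eq:Degrees}
m\geqslant3,\qquad k_1+\dots+k_m=n+1,\qquad1\leqslant k_i\leqslant\frac{n+1}2 .
\end{equation}
For exact forms $F_i=dA_i$ of degree $k_i$, define
\[
T(F_1,\dots,F_m)=\frac1{|\bB^{n+1}|}\int_{\bS^n}A_1\wedge F_2\wedge\dots\wedge F_m .
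\]
This does not depend on the choice of $A_1$. Finally, let $C_{\mathbf k}$ be the best constant in the algebraic Hadamard--Schwarz inequality \cite{IKKS04},
\begin{equation}\label{eq:Alg}
|\theta_1\wedge\dots\wedge\theta_m|\leqslant C_{\mathbf k}|\theta_1|\cdots|\theta_m|,\qquad\theta_i\in\Lambda^{k_i}\R^{n+1}.
\end{equation}
Note that $C_{\mathbf k}=1$ if at most one $k_i$ exceeds $1$.

\begin{theorem}[Sharp inequality for exact forms]\label{thmForms}
Assume \eqref{eq:Degrees}. Then all nonzero $F_i\in\cH^{k_i}$ satisfy
\begin{equation}\label{eq:Forms}
|T(F_1,\dots,F_m)|\leqslant C_{\mathbf k}\|F_1\|\cdots\|F_m\| .
\end{equation}
Moreover, equality holds if, and only if, $F_i=\phi^*\theta_i$ for all $i$, where $\phi$ is a M\"obius transformation and the constant forms $\theta_i$ give equality in \eqref{eq:Alg}.
\end{theorem}

We do not know whether the restriction $k_i\leqslant(n+1)/2$ can be removed.

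The proof combines a center of mass normalization, which goes back to Hersch \cite{Her70}, with a second variation in the directions of the coordinate functions. This scheme is the one used by Frank and Lieb \cite{FL12} for the Hardy--Littlewood--Sobolev inequality; see also Case \cite{Cas21}. Two facts make it applicable to $T$, which contains derivatives and has no sign. First, multiplying each primitive $A_i$ by $e^{k_if}$ multiplies a suitable density of $T$ by $e^{(n+1)f}$, with no derivative of $f$ appearing. Second, the effect of the coordinate functions on the norm \eqref{eq:Norm} can be computed exactly.

We mention some recent related work. Wang and Zhang \cite{WZ26} proved the sharp curl--Sobolev inequality, in which a form of middle degree is measured in a Lebesgue norm. Zhang \cite{Zha26} used it to obtain a sharp Chern--Simons--Sobolev inequality optimized by the Hopf map. We do not use these results.

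The paper is organized as follows. Section \ref{sec-Pre} collects the properties of the spaces $\cH^k$. Theorem \ref{thmForms} is proved in Section \ref{sec-Forms}, and Theorems \ref{thmIso} and \ref{thmWente} in Section \ref{sec-Iso}. Section \ref{sec-Trace} contains the trace inequalities on balls. One spectral computation is postponed to Appendix \ref{apd}.

\tableofcontents

\section{Preliminaries}\label{sec-Pre}

We write $(\cdot,\cdot)$ for the pointwise scalar product of forms, $\langle\cdot,\cdot\rangle$ for the scalar product of $\cH^k$, and $\iota$ for contraction. The index $a$ runs from $1$ to $n+1$, and $X_a=e_a-x_ax$ is the spherical gradient of $x_a$.

For $\ell\geqslant1$, consider the $(k-1)$-forms $A$ on $\R^{n+1}$ which satisfy $\iota_xA=0$ and whose coefficients are homogeneous harmonic polynomials of degree $\ell$. Let $\cE^k_\ell$ be the space of their pull-backs to $\bS^n$. In particular, $\cE^1_\ell$ consists of the spherical harmonics of degree $\ell$. We use the following classical facts \cite{IT78,Fol89}.
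\begin{itemize}
\item The space of $L^2$ forms of degree $k-1$ is the orthogonal sum of the closed forms and the spaces $\cE^k_\ell$, $\ell\geqslant1$.
\item On $\cE^k_\ell$ we have $d^*=0$ and $d^*d=\lambda_{k,\ell}$.
\item The operator $\Delta_H$ is the Casimir operator of $SO(n+1)$. On forms of a given degree it differs from $\nabla^*\nabla$ by a constant.
\end{itemize}
Since $\iota_xA=0$, scalar products of these forms can be computed from their coefficients in $\R^{n+1}$. Hence, for $A\in\cE^k_\ell$ and $A'\in\cE^k_{\ell'}$,
\begin{equation}\label{eq:Selection}
\int_{\bS^n}x_a(A,A')\,d\sigma=0\quad\text{unless }|\ell-\ell'|=1 .
\end{equation}

Each $F\in\cH^k$ has a unique primitive of the form $A=\sum_\ell A_\ell$ with $A_\ell\in\cE^k_\ell$. We call it the \emph{coexact primitive} of $F$. Then $F_\ell=dA_\ell$, and \eqref{eq:Norm} gives, for every smooth $(k-1)$-form $\alpha$,
\begin{equation}\label{eq:Pairing}
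\langle d\alpha,F\rangle=\sum_{\ell\geqslant1}p_\ell\int_{\bS^n}(\alpha,A_\ell)\,d\sigma,\qquad
p_1=k(n+1),\quad\frac{p_{\ell+1}}{p_\ell}=\frac{\ell+n+1-k}{\ell+k-1}.
\end{equation}
The weight $p_\ell$ is comparable to $\ell^{\,n+2-2k}$. Thus $\|F\|$ is equivalent to the $H^{n/2+1-k}$ norm of $A$, and $F\mapsto d(fA)$ is bounded on $\cH^k$ for each smooth function $f$.

Cartan's formula shows that $\cE^k_1$ consists of the forms $\iota_x\theta/k$ with $\theta$ constant, and that $d(\iota_x\theta/k)=\theta$. Since $\int|\iota_x\theta|^2d\sigma=k|\theta|^2/(n+1)$, we get $\|\theta\|=|\theta|$. We denote by $\Pi$ the orthogonal projection of $\cH^k$ onto the constant forms. For $k=1$, formula \eqref{eq:Norm} reads
\begin{equation}\label{eq:k=1}
\|df\|^2=\frac{n+1}{n!}\int_{\bS^n}fP_nf\,d\sigma .
\end{equation}

The next lemma is known. We include the short proof, which follows the spectrum generating method of \cite{BOO96}.

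\begin{lemma}\label{lemInv}
For every M\"obius transformation $\phi$, the map $\phi^*$ is an isometry of $\cH^k$.
\end{lemma}

\begin{proof}
The M\"obius group is generated by $O(n+1)$ and the flows of the fields $X_a$. It therefore suffices to show that $\langle d\mathcal L_{X_a}A,dA\rangle=0$ for smooth coexact $A$. From $\nabla X_a=-x_a\,\mathrm{Id}$ and $[\Delta_H,x_a]=-2\nabla_{X_a}+nx_a$ we obtain
\[
\mathcal L_{X_a}A=\nabla_{X_a}A-(k-1)x_aA=-\frac12[\Delta_H,x_a]A+\Big(\frac n2+1-k\Big)x_aA .
\]
Put $c_\ell=\int x_a(A_\ell,A_{\ell+1})\,d\sigma$. Since $\lambda_{k,\ell+1}-\lambda_{k,\ell}=2\ell+n$, formulas \eqref{eq:Selection} and \eqref{eq:Pairing} give
\[
\langle d\mathcal L_{X_a}A,dA\rangle=\sum_{\ell\geqslant1}\big[(\ell+n+1-k)p_\ell-(\ell+k-1)p_{\ell+1}\big]c_\ell=0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lemBounded}
Assume \eqref{eq:Degrees}. Then $T$ extends to a bounded multilinear form on $\cH^{k_1}\times\dots\times\cH^{k_m}$, invariant under orientation preserving M\"obius transformations. For constant forms $\theta_i$ and $F\in\cH^{k_1}$,
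\begin{equation}\label{eq:TConst}
\begin{aligned}
T(\theta_1,\dots,\theta_m)&=*(\theta_1\wedge\dots\wedge\theta_m),\\
T(F,\theta_2,\dots,\theta_m)&=T(\Pi F,\theta_2,\dots,\theta_m).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Let the $F_i$ be smooth, with coexact primitives $A_i$. View $A_i$ as a map from $\bS^n$ to $\Lambda^{k_i-1}\R^{n+1}$, and let $\widetilde A_i$ be its harmonic extension to the ball. Harmonic extension gains half a derivative, so $\|F_i\|$ controls the norm of $d\widetilde A_i$ in
\[
H^{\frac{n+1}2-k_i}(\bB^{n+1})\subset L^{\frac{n+1}{k_i}}(\bB^{n+1}).
\]
By Stokes' theorem,
\[
T(F_1,\dots,F_m)=\frac1{|\bB^{n+1}|}\int_{\bB^{n+1}}d\widetilde A_1\wedge\dots\wedge d\widetilde A_m ,
\]
and H\"older's inequality proves boundedness. The same formula gives \eqref{eq:TConst}. Indeed, for $A\in\cE^k_\ell$ the coefficients of $d\widetilde A$ are homogeneous harmonic polynomials of degree $\ell-1$, and these have mean zero if $\ell\geqslant2$. The invariance follows by a change of variables.
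\end{proof}

The last ingredient describes multiplication of the primitive by the coordinate functions. For $k=1$ it is the commutator identity familiar from the Frank--Lieb method; see \cite{Cas21}.

\begin{proposition}\label{propMult}
Let $F\in\cH^k$ have coexact primitive $A$. Then
\begin{equation}\label{eq:Mult}
\|F\|^2+\sum_a\|d(x_aA)\|^2=\frac{n+1}k\|F\|^2-\frac{n+1-2k}k\,\mathcal D(F),
\end{equation}
where
\[
\mathcal D(F)=\sum_{\ell\geqslant2}\Big(1-\frac{\lambda_{k,1}}{\lambda_{k,\ell}}\Big)\|F_\ell\|^2\geqslant\Big(1-\frac{\lambda_{k,1}}{\lambda_{k,2}}\Big)\|F-\Pi F\|^2 .
\]
\end{proposition}

The proof is given in Appendix \ref{apd}.

\section{Sharp inequality for exact forms}\label{sec-Forms}

We assume \eqref{eq:Degrees} throughout this section.

\subsection{Rescaling the primitives}

For $F_i\in\cH^{k_i}$ with coexact primitives $A_i$, set
\begin{equation}\label{eq:Curve}
F_i^a(t)=d\big(e^{tk_ix_a}A_i\big),\qquad\tau_a(t)=T\big(F_1^a(t),\dots,F_m^a(t)\big).
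\end{equation}
The curve $F_i^a$ is smooth in $\cH^{k_i}$. Its first two derivatives at $t=0$ are $k_i\,d(x_aA_i)$ and $k_i^2\,d(x_a^2A_i)$.

\begin{lemma}\label{lemCone}
We have $\sum_a\tau_a''(0)=(n+1)^2\,T(F_1,\dots,F_m)$.
\end{lemma}

\begin{proof}
Both sides are continuous in the $F_i$, so we may assume that these are smooth. On $\R\times\bS^n$, with first coordinate $s$, consider the $n$-form
\[
\Xi=e^{k_1s}A_1\wedge d(e^{k_2s}A_2)\wedge\dots\wedge d(e^{k_ms}A_m).
\]
Since $\sum_ik_i=n+1$, it equals $e^{(n+1)s}$ times a form invariant under translations in $s$. Hence $d\X\!i$, being of top degree, satisfies
\[
d\Xi=(n+1)e^{(n+1)s}\,ds\wedge\mu
\]
for some $n$-form $\mu$ on $\bS^n$.

Let $f\in C^\infty(\bS^n)$ and apply Stokes' theorem on $\{-L\leqslant s\leqslant f(x)\}$. The contribution of $\{s=-L\}$ tends to zero as $L\to\infty$. We obtain
\[
\int_{\bS^n}e^{k_1f}A_1\wedge d(e^{k_2f}A_2)\wedge\dots\wedge d(e^{k_mf}A_m)=\int_{\bS^n}e^{(n+1)f}\mu .
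\]
Now take $f=tx_a$, differentiate twice at $t=0$, and use $\sum_ax_a^2=1$.
\end{proof}

\subsection{A center of mass for exact forms}

For a nonzero $F\in\cH^k$ with coexact primitive $A$, define $b(F)\in\R^{n+1}$ by
\[
b_a(F)=\frac{\langle d(x_aA),F\rangle}{\|F\|^2}.
\]
M\"obius transformations do not preserve coexactness, so Hersch's argument needs a small addition.

\begin{lemma}\label{lemCenter}
Given nonzero $F_i\in\cH^{k_i}$, there is an orientation preserving M\"obius transformation $\phi$ such that $\sum_ik_i\,b(\phi^*F_i)=0$.
\end{lemma}

\begin{proof}
For $\xi\in\bB^{n+1}$ let
\begin{equation}\label{eq:gamma}
\gamma_\xi(x)=\xi+\frac{(1-|\xi|^2)(x+\xi)}{|x+\xi|^2}.
\end{equation}
This is an orientation preserving M\"obius transformation of $\bS^n$. If $\xi\to\xi_0\in\bS^n$, then $\gamma_\xi(x)\to\xi_0$ for all $x\neq-\xi_0$.

Let $k\leqslant(n+1)/2$, let $F\in\cH^k$, and let $A^\xi$ be the coexact primitive of $F^\xi=(\gamma_\xi^{-1})^*F$. We claim that
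\[
B(\xi)=\big(\langle d(x_aA^\xi),F^\xi\rangle\big)_a
\]
extends continuously to the closed ball, with $B(\xi_0)=\|F\|^2\xi_0$ on $\bS^n$.

By Lemma \ref{lemInv}, $B(\xi)$ is a quadratic expression in $F$ which is bounded uniformly in $\xi$. Hence it suffices to prove the claim when the expansion of $F$ is finite. Continuity in the open ball is then clear. Let $A$ be the coexact primitive of $F$, and put $J=\sum_\ell p_\ell A_\ell$ and $\alpha^\xi=\gamma_\xi^*A^\xi$. Then $J$ is smooth and $d\alpha^\xi=F$. Lemma \ref{lemInv} and \eqref{eq:Pairing} give
\begin{equation}\label{eq:B}
B(\xi)=\int_{\bS^n}(\alpha^\xi,J)\,\gamma_\xi\,d\sigma,\qquad\int_{\bS^n}(\alpha^\xi,J)\,d\sigma=\|F\|^2 .
\end{equation}

Next we check that the forms $\alpha^\xi$ are bounded in $L^2$. If $k=1$, then $\alpha^\xi=A-\int A\circ\gamma_\xi^{-1}d\sigma$, so $|\alpha^\xi|\leqslant2\max|A|$. If $k\geqslant2$, then the $L^{n/(k-1)}$ norm of $(k-1)$-forms is conformally invariant, and $n/(k-1)>2$. By the Sobolev inequality,
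\[
\|\alpha^\xi\|_{L^{n/(k-1)}}=\|A^\xi\|_{L^{n/(k-1)}}\leqslant C\|F^\xi\|=C\|F\| .
\]
Since $\gamma_\xi\to\xi_0$ in $L^2$, the claim follows from \eqref{eq:B}.

Consequently, $\xi\mapsto(n+1)^{-1}\sum_ik_i\,b(F_i^\xi)$ extends to a continuous map on the closed ball which is the identity on $\bS^n$. By Brouwer's theorem, it has a zero in the open ball.
\end{proof}

\subsection{Maximizing sequences: Proof of Theorem \ref{thmForms}}

Let $S$ be the best constant in \eqref{eq:Forms}. By Lemma \ref{lemBounded}, we have $1\leqslant C_{\mathbf k}\leqslant S<\infty$.

We use the smooth variational principle of Borwein and Preiss \cite{BP87} in the following form \cite[Chapter 1, Theorem 4.2]{CLSW98}. Let $\Phi:H\to[-\infty,\infty)$ be upper semicontinuous and bounded above on a Hilbert space $H$. Let $\delta,\rho>0$, and suppose that $\Phi(F)>\sup\Phi-\delta$. Then there are $G,Z\in H$ with $\|Z-F\|<\rho$ and $\|G-Z\|<\rho$ such that $\Phi-\delta\rho^{-2}\|\cdot-Z\|^2$ attains its maximum at $G$.

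\begin{proposition}\label{propCompact}
Let $F^{(j)}=(F_1^{(j)},\dots,F_m^{(j)})$ satisfy $\|F_i^{(j)}\|=1$ and $T(F^{(j)})\to S$. Then, along a subsequence, there are orientation preserving M\"obius transformations $\phi_j$ and constant forms $\theta_i$ such that $\phi_j^*F_i^{(j)}\to\theta_i$ in $\cH^{k_i}$ for every $i$. If $F^{(j)}$ does not depend on $j$, then $\phi_j$ can be chosen independent of $j$.
\end{proposition}

\begin{proof}
There are four steps. All implied constants depend only on $n$.

\medskip\noindent\textbf{Step 1}. We first pass to exact maximizers of a perturbed problem. On $H=\prod_i\cH^{k_i}$, define
\[
\Phi(F)=\log T(F)-\sum_i\log\|F_i\|
\]
if $T(F)>0$ and $\min_i\|F_i\|\geqslant1/2$, and $\Phi(F)=-\infty$ otherwise. This function is upper semicontinuous, and its supremum is $\log S$.

Choose positive $\delta_j\to0$ with $\Phi(F^{(j)})>\log S-\delta_j$, and apply the variational principle with $\rho=\delta_j^{1/4}$. We obtain $G^{(j)}$ and $Z^{(j)}$, both at distance $o(1)$ from $F^{(j)}$, such that $G^{(j)}$ maximizes
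\[
\Phi-\eta_j\|\cdot-Z^{(j)}\|^2,\qquad\eta_j=\delta_j^{1/2}.
\]
In particular, $\|G_i^{(j)}\|\to1$ and $T(G^{(j)})\to S$. If $F^{(j)}$ does not depend on $j$, we simply take $G^{(j)}=Z^{(j)}=F^{(j)}$ and $\eta_j=0$.

\medskip\noindent\textbf{Step 2}. Let $\phi_j$ be given by Lemma \ref{lemCenter} for $G^{(j)}$. The map $\phi_j^*$ is an isometry of $H$ which preserves $\Phi$. Applying it to $F^{(j)}$, $G^{(j)}$ and $Z^{(j)}$, we may assume that
\begin{equation}\label{eq:Centered}
\sum_ik_i\,b(G_i^{(j)})=0 .
\end{equation}

\medskip\noindent\textbf{Step 3}. Now we take the second variation. We drop the index $j$ and form the curves $G^a(t)$ and the functions $\tau_a$ of \eqref{eq:Curve} from $G$. The first two derivatives of $\|G^a(t)-Z\|^2$ at $t=0$ are bounded. Hence maximality gives
\begin{equation}\label{eq:Variation}
\frac d{dt}\Phi(G^a(t))\Big|_{t=0}=O(\eta),\qquad\frac{d^2}{dt^2}\Phi(G^a(t))\Big|_{t=0}\leqslant O(\eta).
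\end{equation}
The first derivative equals $\tau_a'(0)/\tau_a(0)-\sum_ik_ib_a(G_i)$. By \eqref{eq:Centered}, it follows that $\tau_a'(0)/\tau_a(0)=O(\eta)$. Lemma \ref{lemCone} then yields
\begin{equation}\label{eq:SecondT}
\sum_a(\log\tau_a)''(0)=(n+1)^2+O(\eta^2).
\end{equation}
Let $A_i$ be the coexact primitive of $G_i$. Using $\sum_ad(x_a^2A_i)=G_i$ and Proposition \ref{propMult}, we get
\begin{equation}\label{eq:SecondN}
\begin{aligned}
\sum_a\frac{d^2}{dt^2}\log\|G_i^a(t)\|\Big|_{t=0}
&=k_i^2\,\frac{\|G_i\|^2+\sum_a\|d(x_aA_i)\|^2}{\|G_i\|^2}-2k_i^2|b(G_i)|^2\\
&\leqslant k_i(n+1)-k_i(n+1-2k_i)\frac{\mathcal D(G_i)}{\|G_i\|^2}.
\end{aligned}
\end{equation}
Sum the second relation in \eqref{eq:Variation} over $a$, and insert \eqref{eq:SecondT} and \eqref{eq:SecondN}. Since $\sum_ik_i(n+1)=(n+1)^2$, the leading terms cancel and we are left with
\[
\sum_ik_i(n+1-2k_i)\frac{\mathcal D(G_i)}{\|G_i\|^2}\leqslant O(\eta).
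\]
Every term on the left is nonnegative by \eqref{eq:Degrees}. Therefore $\|G_i^{(j)}-\Pi G_i^{(j)}\|\to0$ whenever $k_i<(n+1)/2$. The constant forms make up a finite-dimensional space, so along a subsequence each of these $G_i^{(j)}$ converges to a constant form $\theta_i$ of length one.

\medskip\noindent\textbf{Step 4}. Since $m\geqslant3$, at most one of the degrees equals $(n+1)/2$. Suppose that one does. By the Stokes formula in the proof of Lemma \ref{lemBounded}, permuting the factors changes $T$ at most by a sign, so we may assume that it is $k_1$. By \eqref{eq:TConst},
\[
S+o(1)=T(G^{(j)})=T(\Pi G_1^{(j)},\theta_2,\dots,\theta_m)+o(1)\leqslant S\|\Pi G_1^{(j)}\|+o(1).
\]
Since $\|G_1^{(j)}\|\to1$, this forces $\|G_1^{(j)}-\Pi G_1^{(j)}\|\to0$. Thus a subsequence of $G_1^{(j)}$ also converges to a constant form. As $\|F^{(j)}-G^{(j)}\|\to0$, the proposition follows.
\end{proof}

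We can now prove Theorem \ref{thmForms}. Applying Proposition \ref{propCompact} to any normalized maximizing sequence, we find
\[
S=T(\theta_1,\dots,\theta_m)\leqslant C_{\mathbf k}.
\]
This is \eqref{eq:Forms}. If equality holds, we normalize the $F_i$ and, if necessary, change the sign of $F_1$. The last assertion of the proposition then shows that $F_i=\phi^*\theta_i$, and by \eqref{eq:TConst} the $\theta_i$ give equality in \eqref{eq:Alg}. The converse follows from Lemma \ref{lemInv} and \eqref{eq:TConst}.

\subsection{A Chern--Simons type inequality}

Here is an explicit case in which all factors are $2$-forms.

\begin{corollary}\label{corCS}
Let $m\geqslant3$, and let $A$ be a smooth $1$-form on $\bS^{2m-1}$. Then
\[
\Big|\int_{\bS^{2m-1}}A\wedge(dA)^{m-1}\Big|\leqslant\Big(\frac\pi{\sqrt m}\,\|dA\|\Big)^m .
\]
Moreover, equality holds if, and only if, $dA$ is a multiple of the pull-back of $\sum_{i=1}^mdx_{2i-1}\wedge dx_{2i}$ by a M\"obius transformation.
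\end{corollary}

\begin{proof}
After an orthogonal transformation, a constant $2$-form is $\theta=\sum_it_i\,dx_{2i-1}\wedge dx_{2i}$ with $t_i\geqslant0$. Hence
\[
|\theta^m|=m!\,t_1\cdots t_m\leqslant m!\,m^{-m/2}|\theta|^m,
\]
with equality exactly when all the $t_i$ agree. By Banach's theorem, a symmetric multilinear form on a Euclidean space attains its norm on the diagonal. Thus $C_{\mathbf k}=m!\,m^{-m/2}$. Since $|\bB^{2m}|=\pi^m/m!$, Theorem \ref{thmForms} gives the result.
\end{proof}

\section{Isoperimetric and Wente inequalities of order $n$}\label{sec-Iso}

We now take $m=n+1$ and all $k_i=1$. Then \eqref{eq:Alg} is Hadamard's determinant inequality. Thus $C_{\mathbf k}=1$, and nonzero vectors give equality exactly when they are mutually orthogonal.

\subsection{Sharp isoperimetric inequality on $\bS^n$: Proof of Theorem \ref{thmIso}}

The first step proves \eqref{eq:Iso}. The other two prove \eqref{eq:Stab} by the method of Bianchi and Egnell \cite{BE91}.

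\medskip\noindent\textbf{Step 1}. By \eqref{eq:V} and \eqref{eq:k=1},
\[
V(u)=T(du_1,\dots,du_{n+1}),\qquad E(u)=\frac1{n+1}\sum_i\|du_i\|^2 .
\]
Theorem \ref{thmForms} and the inequality between the geometric and arithmetic means give
\begin{equation}\label{eq:AMGM}
|V(u)|\leqslant\prod_i\|du_i\|\leqslant E(u)^{\frac{n+1}2}.
\end{equation}
For nonconstant $u$, equality holds throughout if, and only if, $du_i=\phi^*\theta_i$ with mutually orthogonal $\theta_i$ of the same length. This means that $u\in\cM$. Constant maps lie in $\cM$ and also give equality.

\medskip\noindent\textbf{Step 2}. Next we expand around the identity map $x$. From now on, maps are taken modulo constants and orthogonality refers to $E$. Let $\mathcal T$ be the span of the map $x$, the maps $Kx$ with $K$ skew-symmetric, and the maps $x_ax$. We claim that
\begin{equation}\label{eq:Local}
E(x+v)-|V(x+v)|^{\frac2{n+1}}\geqslant\frac{n-1}{n+1}E(v)-O\big(E(v)^{3/2}\big)
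\end{equation}
for small $v\perp\mathcal T$.

Denote the harmonic extension of $v$ by the same letter. Since $v\perp x$, we have $E(x+v)=1+E(v)$ and $\int_{\bB^{n+1}}\operatorname{div}v\,dx=0$. Expanding $\det(I+Dv)$ and using Lemma \ref{lemBounded}, we get
\[
V(x+v)^{\frac2{n+1}}=1+q(v,v)+O\big(E(v)^{3/2}\big),
\]
where $q$ is the symmetric bilinear form
\[
q(v,w)=\frac1{\omega_n}\int_{\bB^{n+1}}\big[\operatorname{div}v\operatorname{div}w-\operatorname{tr}(Dv\,Dw)\big]dx .
\]
For smooth $v$ and $w$, the divergence theorem gives
\[
q(v,w)=\int_{\bS^n}w\cdot Lv\,d\sigma,\qquad Lv=x\operatorname{div}v-\nabla(x\cdot v)+v .
\]
In this step all derivatives are Euclidean.

The spectrum of $L$ is known from \cite{LZ22}, and we rederive it. Let the components of $v$ be homogeneous harmonic polynomials of degree $\ell\geqslant1$. Then $x\cdot v$ is biharmonic, so $x\cdot v=Y_{\ell+1}+|x|^2Y_{\ell-1}$ with harmonic polynomials of the indicated degrees. It follows that $v$ is a sum of harmonic fields of the following three types, on which $L$ is computed directly.
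\[
\begin{array}{lll}
\text{(i)}& v=\nabla Y_{\ell+1},& Lv=-\ell v;\\[2pt]
\text{(ii)}& x\cdot v=0,\ \text{and hence }\operatorname{div}v=0,& Lv=v;\\[2pt]
\text{(iii)}& v=(2\ell+n-3)Y_{\ell-1}\,x-|x|^2\nabla Y_{\ell-1},\quad& Lv=(\ell+n-1)v .
\end{array}
\]
Fields of different types or degrees are orthogonal in $L^2(\bS^n)$, because $L$ is symmetric. In degree $\ell$ we have $E(v)=\binom{\ell+n-1}n\int|v|^2d\sigma$.

The space $\mathcal T$ consists of types (ii) and (iii) for $\ell=1$, together with type (iii) for $\ell=2$. On the remaining components, the ratio $q(v,v)/E(v)$ is negative for type (i) and at most $1/(n+1)$ for type (ii). For type (iii) with $\ell\geqslant3$, it equals
\[
n\binom{\ell+n-2}{n-1}^{-1}\leqslant\frac2{n+1}.
\]
This proves \eqref{eq:Local}.

\medskip\noindent\textbf{Step 3}. Suppose that \eqref{eq:Stab} fails. Then there are maps $u^{(j)}$ with $E(u^{(j)})=1$ and $V(u^{(j)})\geqslant0$ such that
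\begin{equation}\label{eq:Contra}
E(u^{(j)})-V(u^{(j)})^{\frac2{n+1}}<\frac1j\inf_{w\in\cM}E(u^{(j)}-w)\leqslant\frac1j .
\end{equation}
By \eqref{eq:AMGM}, $\|du_i^{(j)}\|\to1$ for each $i$. We apply Proposition \ref{propCompact} and the equality case of Hadamard's inequality. After passing to a subsequence and composing with M\"obius transformations, we may assume that $u^{(j)}\to x$.

The maps $r\phi$, with $r>0$ and $\phi$ orientation preserving, are parametrized by $(r,Q,\xi)\mapsto rQ\gamma_\xi$, where $Q\in SO(n+1)$ and $\gamma_\xi$ is given by \eqref{eq:gamma}. The differential of this parametrization at $(1,I,0)$ is injective, with range $\mathcal T$. Choose $r_j\phi_j$ closest to $u^{(j)}$ in the image of a small compact neighborhood of $(1,I,0)$. For large $j$ the minimizing parameter is an interior point, and hence
\[
u^{(j)}=r_j(x+v_j)\circ\phi_j,\qquad v_j\perp\mathcal T,\quad E(v_j)\to0 .
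\]
The infimum in \eqref{eq:Contra} is at most $r_j^2E(v_j)$. By \eqref{eq:Local}, the left-hand side of \eqref{eq:Contra} is at least $(\frac{n-1}{n+1}-o(1))\,r_j^2E(v_j)$. This contradicts \eqref{eq:Contra} for large $j$, and Theorem \ref{thmIso} is proved.

\subsection{Sharp Wente inequality on $\R^n$: Proof of Theorem \ref{thmWente}}

By the conformal covariance of $P_n$, the map $f\mapsto f\circ\mathcal S$ identifies $H^{n/2}(\bS^n)$ modulo constants with $\dot H^{n/2}(\R^n)$, and
\[
\int_{\bS^n}fP_nf\,d\omega=\|f\circ\mathcal S\|^2_{\dot H^{n/2}};
\]
see \cite{Bra95}. In view of \eqref{eq:k=1} and $|\bB^{n+1}|=\omega_n/(n+1)$, the first inequality in \eqref{eq:AMGM} becomes
\begin{equation}\label{eq:Jacobian}
\Big|\int_{\R^n}u_{n+1}\det D(u_1,\dots,u_n)\,dx\Big|\leqslant W_n\prod_{i=1}^{n+1}\|u_i\|_{\dot H^{n/2}} .
\end{equation}
By Theorem \ref{thmForms}, nonconstant functions give equality here exactly when $u_i=y_i+r_i(\phi\circ\mathcal S)_i$ for $1\leqslant i\leqslant n+1$.

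The solution $\psi$ is the Riesz representative of the integral in \eqref{eq:Jacobian}, regarded as a linear functional of $u_{n+1}$. This proves \eqref{eq:Wente}. Equality holds in \eqref{eq:Wente} if, and only if, it holds in \eqref{eq:Jacobian} for some nonconstant $u_{n+1}$. Theorem \ref{thmWente} follows.

\subsection{Least energy solutions of the $H$-system of order $n$}

The critical points of $\frac12E-\frac1{n+1}V$ are the finite energy weak solutions of
\begin{equation}\label{eq:Hsystem}
P_nu=n!\,\partial_1u\times\dots\times\partial_nu ,
\end{equation}
where $w\cdot(z_1\times\dots\times z_n)=\det(w,z_1,\dots,z_n)$. For $n=2$ this is the system whose solutions were classified in \cite{BC85}.

\begin{corollary}
Every nonconstant finite energy weak solution of \eqref{eq:Hsystem} satisfies $E(u)\geqslant1$. Equality holds if, and only if, $u=y+\phi$ with $y\in\R^{n+1}$ and $\phi$ an orientation preserving M\"obius transformation.
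\end{corollary}

\begin{proof}
Testing the equation with $u$ gives $E(u)=V(u)\leqslant E(u)^{(n+1)/2}$. Both assertions now follow from Theorem \ref{thmIso}.
\end{proof}

\section{Trace inequalities of orders four and six for the Jacobian}\label{sec-Trace}

For odd $n$ the operator $P_n$ is nonlocal, but its energy is the trace of a local energy on the ball. We use this to turn \eqref{eq:Iso} into local inequalities when $n=3$ and $n=5$. In this section $\nabla$ and $\Delta$ are Euclidean, $\nabla_{\bS}$ and $\Delta_{\bS}$ are their counterparts on the sphere, and $\partial_\nu$ is the radial derivative.

\begin{theorem}[Jacobian trace inequality of order four]\label{thmTrace4}
Let $U:\overline{\bB^4}\to\R^4$ be smooth, with boundary values $u$, and suppose that $\partial_\nu U=0$ on $\bS^3$. Then
\[
24\sqrt2\,\pi\,\Big|\int_{\bB^4}\det DU\,dx\Big|^{1/2}\leqslant\int_{\bB^4}|\Delta U|^2dx+2\int_{\bS^3}|\nabla_{\bS}u|^2d\omega .
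\]
Moreover, equality holds if, and only if, $\Delta^2U=0$ and $u\in\cM$.
\end{theorem}

\begin{theorem}[Jacobian trace inequality of order six]\label{thmTrace6}
Let $U:\overline{\bB^6}\to\R^6$ be smooth, with boundary values $u$, and suppose that $\partial_\nu U=0$ and $\partial_\nu^2U=\frac13\Delta_{\bS}u$ on $\bS^5$. Then
\[
\begin{aligned}
320\sqrt[3]6\,\pi^2\,\Big|\int_{\bB^6}\det DU\,dx\Big|^{1/3}
\leqslant{}&\int_{\bB^6}|\nabla\Delta U|^2dx\\
&+\frac{64}9\int_{\bS^5}|\Delta_{\bS}u|^2d\omega+16\int_{\bS^5}|\nabla_{\bS}u|^2d\omega .
\end{aligned}
\]
Moreover, equality holds if, and only if, $\Delta^3U=0$ and $u\in\cM$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thmTrace4} and \ref{thmTrace6}]
The energy of order four and its boundary condition are those of Ache and Chang \cite{AC17}. The energy of order six, and the evaluation of both energies on spherical harmonics, are taken from Ng\^o, Nguyen and Phan \cite{NNP20}.

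For fixed $u$, the biharmonic, respectively triharmonic, extension is the unique minimizer of the interior integral under the stated boundary conditions. Let $Y$ be a spherical harmonic of degree $\ell$ with $\int Y^2d\omega=1$. For $n=3$ its extension is $(1+\frac\ell2(1-r^2))\,r^\ell Y$, which has interior energy $2\ell^2(\ell+2)$. For $n=5$ its extension is
\[
\frac1{12}\big[(\ell+3)(\ell+4)-2\ell(\ell+4)r^2+\ell(\ell+1)r^4\big]r^\ell Y ,
\]
which has interior energy $\frac89\ell^2(\ell+4)(3\ell^2+10\ell+1)$. Adding the boundary terms gives, respectively,
\[
2\ell(\ell+1)(\ell+2)\qquad\text{and}\qquad\frac83\,\ell(\ell+1)(\ell+2)(\ell+3)(\ell+4).
\]
Since $\omega_3=2\pi^2$ and $\omega_5=\pi^3$, the right-hand sides in the two theorems are at least $24\pi^2E(u)$ and $320\pi^3E(u)$. Equality holds exactly for the polyharmonic extensions. It remains to apply Theorem \ref{thmIso} and \eqref{eq:V}, with $|\bB^4|=\pi^2/2$ and $|\bB^6|=\pi^3/6$.
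\end{proof}

\appendix

\section{Proof of Proposition \ref{propMult}}\label{apd}

Let $\pi_\ell$ be the $L^2$ projection onto $\cE^k_\ell$, and put $\pi_0=0$. Each operator $\sum_ax_a\pi_\ell x_a$ commutes with rotations, and hence with the Casimir operator $\Delta_H$. So there are no cross terms between different components $A_\ell$ in $\sum_a\|d(x_aA)\|^2$. By continuity, we may therefore assume that $A\in\cE^k_\ell$ and $\int|A|^2d\sigma=1$. Put
\[
\alpha=\ell+k-1,\qquad\beta=\ell+n-k,\qquad h=\beta-\alpha=n+1-2k,
\]
so that $\lambda_{k,\ell}=\alpha\beta$, and let
\[
w_\pm=\sum_a\int_{\bS^n}|\pi_{\ell\pm1}(x_aA)|^2d\sigma .
\]
By \eqref{eq:Selection}, the form $x_aA$ is the orthogonal sum of $\pi_{\ell+1}(x_aA)$, $\pi_{\ell-1}(x_aA)$, and a closed form $C_a$. Hence \eqref{eq:Pairing} gives
\begin{equation}\label{eq:R}
R:=\frac{\sum_a\|d(x_aA)\|^2}{\|dA\|^2}=\frac{\beta+1}\alpha\,w_++\frac{\alpha-1}\beta\,w_- .
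\end{equation}
We derive two linear relations between $w_+$ and $w_-$.

First, $\sum_ax_a\,dx_a=0$ and $\sum_a|dx_a\wedge A|^2=(n+1-k)|A|^2$ on $\bS^n$. It follows that
\[
\sum_a|d(x_aA)|^2=|dA|^2+(n+1-k)|A|^2 .
\]
Since $n+1-k=h+k$, integration gives
\begin{equation}\label{eq:Rel1}
(\alpha+1)(\beta+1)w_++(\alpha-1)(\beta-1)w_-=\alpha\beta+h+k .
\end{equation}

Second, we claim that
\begin{equation}\label{eq:Rel2}
(\alpha-1)(\beta+1)(1-w_+-w_-)=k-1 .
\end{equation}
Note that $1-w_+-w_-=\sum_a\int|C_a|^2d\sigma$.

\medskip\noindent\textbf{The case $k=1$}. If $\ell=1$, then $\alpha-1=0$. If $\ell\geqslant2$, then $C_a$ is the mean value of $x_aA$, which vanishes. In both cases \eqref{eq:Rel2} holds.

\medskip\noindent\textbf{The case $k\geqslant2$}. Here $C_a$ is exact, and
\[
d^*C_a=d^*(x_aA)=-\iota_{X_a}A=-\iota_{e_a}A .
\]
The last form has homogeneous harmonic coefficients of degree $\ell$ and is annihilated by $\iota_x$. It therefore lies in $\cE^{k-1}_\ell$, where the eigenvalue is $\lambda_{k-1,\ell}=(\alpha-1)(\beta+1)$. Consequently,
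\[
(\alpha-1)(\beta+1)\int_{\bS^n}|C_a|^2d\sigma=\int_{\bS^n}|\iota_{e_a}A|^2d\sigma .
\]
Summing over $a$ and using $\sum_a|\iota_{e_a}A|^2=(k-1)|A|^2$, we obtain \eqref{eq:Rel2}.

\medskip
Now add $h+1$ times \eqref{eq:Rel1} to $h-1$ times \eqref{eq:Rel2}. The coefficient of $w_+$ becomes $2\beta(\beta+1)$, and that of $w_-$ becomes $2\alpha(\alpha-1)$. Using \eqref{eq:R} and $(\alpha-1)(\beta+1)=\alpha\beta-h-1$, we arrive at
\[
2\alpha\beta R=2\alpha\beta+2h(h+k).
\]
Since $\lambda_{k,1}=k(h+k)$, this means that
\[
1+R=2+\frac hk\,\frac{\lambda_{k,1}}{\lambda_{k,\ell}}=\frac{n+1}k-\frac{n+1-2k}k\Big(1-\frac{\lambda_{k,1}}{\lambda_{k,\ell}}\Big),
\]
which is \eqref{eq:Mult}.

\end{document}
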